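\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\q}{/\!\!/}
\newcommand{\dv}{\mathrm{dv}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
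\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[HKL for K3 surfaces with Mukai models]{The Hassett--Keel--Looijenga program for K3 surfaces with Mukai models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cF_g$ be the moduli space of polarized K3 surfaces of genus $3\le g\le 10$ or $g=12$. We construct an effective divisor $\Delta$ on $\cF_g$ for which the bigraded ring of automorphic forms with poles on $\Delta$ is finitely generated. For $g\le 10$ the Hassett--Keel--Looijenga models $\cF(s)=\Proj R(\cF_g,\lambda+s\Delta)$ lead from the Baily--Borel compactification to Mukai's GIT quotient through finitely many walls. For $s>0$ they are good moduli spaces of Gorenstein canonical Fano varieties with a linear system. We deduce that every Du Val K3 surface of degree $6$, $10$ or $22$ lies on a unique Gorenstein canonical degeneration of the quadric threefold, of $V_5$ or of $V_{22}$ respectively.
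\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\cF=\cF_g$ be the coarse moduli space of primitively polarized K3 surfaces of degree $2g-2$ with at worst Du Val singularities. It is a locally symmetric variety of dimension $19$. Write $\lambda$ for the Hodge bundle and $\cF^*=\Proj R(\cF,\lambda)$ for the Baily--Borel compactification.

Throughout the paper $3\le g\le 10$ or $g=12$. A general member of $\cF$ is then cut out on a Fano manifold $X$ of dimension $n=r+2$, with $-K_X=rL$, by an $r$-dimensional subspace $W$ of $V=H^0(X,L)$. These \emph{Mukai models} \cite{Muk88} are listed in Table \ref{tab}, where $N=\dim V$.

\begin{table}[ht]
\centering\small
\renewcommand*{\arraystretch}{1.2}
\begin{tabular}{|c|l|c|c|c|}
\hline
$g$ & $X$ & $L$ & $r$ & $N$\\ \hline
3 & $\bP^3$ & $\cO(4)$ & 1 & 35\\ \hline
4 & quadric threefold $Q$ & $\cO(3)$ & 1 & 30\\ \hline
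5 & $\bP^5$ & $\cO(2)$ & 3 & 21\\ \hline
6 & quintic del Pezzo threefold $V_5$ & $\cO(2)$ & 1 & 23\\ \hline
7 & spinor tenfold & $\cO(1)$ & 8 & 16\\ \hline
8 & $\Gr(2,6)$ & $\cO(1)$ & 6 & 15\\ \hline
9 & Lagrangian Grassmannian $\mathrm{LG}(3,6)$ & $\cO(1)$ & 4 & 14\\ \hline
10 & adjoint variety of $G_2$ & $\cO(1)$ & 3 & 14\\ \hline
12 & any smooth threefold $V_{22}$ & $-K_X$ & 1 & 14\\ \hline
\end{tabular}
\medskip
\caption{Mukai models}\label{tab}
\end{table}

For $g\le 10$ the manifold $X$ is rigid, and
\[
\overline M^{GIT}=\Gr(r,V)\q\Aut(X)
\]
is a second projective model of $\cF$. The Hassett--Keel--Looijenga (HKL) program of Laza and O'Grady \cite{LO19} seeks to join the two models by the schemes
\[
\cF(s)=\Proj R(\cF,\lambda+s\Delta),\qquad s\in\bQ_{\ge0}.
\]
Following the formulation that Pan, Si and Wu give for del Pezzo pairs \cite[Conjecture 1.1]{PSW}, we state it as follows.

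\begin{prob}[HKL for $\cF_g$]\label{prob}
Find an effective $\bQ$-divisor $\Delta$ on $\cF$ such that
\begin{enumerate}
\item the rings $R(\cF,\lambda+s\Delta)$ are finitely generated;
\item for $g\le10$, the models $\cF(s)$ interpolate between $\cF^*$ and $\overline M^{GIT}$;
\item the models $\cF(s)$ with $s>0$ are moduli spaces of Fano pairs.
\end{enumerate}
\end{prob}

Degree $2$ goes back to Shah and Looijenga \cite{Loo03}. Looijenga's method needs the hyperplanes of $\Delta$ to have no intersections of very small dimension, and this already fails in degree $4$. That case was settled by Ascher, DeVleming and Liu \cite{ADL23}, who found every wall for the K-moduli of $(\bP^3,cS)$. To our knowledge the problem was open in every degree above $4$.

\subsection{Main results}
We solve Problem \ref{prob} for all the genera in Table \ref{tab}, by one argument.

\begin{thm}\label{mainthm1}
There is an effective $\bQ$-divisor $\Delta$ on $\cF$ with the following properties.
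\begin{enumerate}
\item The ring $\bigoplus_{k,m\ge0}H^0(\cF,\lfloor k\lambda+m\Delta\rfloor)$ is finitely generated.
\item We have $\cF(0)=\cF^*$, and $\cF(s)$ changes only at finitely many rational values of $s$. For $s<s'$ the map $\cF(s)\dashrightarrow\cF(s')$ is a birational contraction, and it is an isomorphism on $\cF\setminus\Supp\Delta$.
\item Let $g\le10$. Then $\Supp\Delta$ is the union of the Noether--Lefschetz divisors whose general member is not a section of $X$, and $\cF(s)\cong\overline M^{GIT}$ for $s\gg0$.
\end{enumerate}
\end{thm}

The divisor $\Delta$ is defined in \eqref{Delta}. It is canonical for $g\le10$, and its class is canonical for $g=12$. The objects parametrized by $\cF(s)$ are the following.

\begin{defn}\label{defss}
Let $X$ be a normal projective variety of dimension $r+2$ and $L$ an ample line bundle with $K_X+rL\sim0$. We call $(X,L)$ \emph{admissible} if $|L|\neq\emptyset$ and
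\[
A_X(E)>r\cdot\ord_E|L|
\]
for every prime divisor $E$ over $X$, where $A_X$ is the log discrepancy. In particular $X$ is Gorenstein and canonical. Suppose that $(X,L)$ is admissible, $V=H^0(X,L)$ has dimension $N$, and $W\subset V$ has dimension $r$. For $0\le c<1$ we call $(X,L,W)$ \emph{$c$-semistable} if
\begin{equation}\label{lc}
\Big(X,\ c\,(H_1+\dots+H_r)+(1-c)\tfrac rN\,(D_1+\dots+D_N)\Big)
\end{equation}
is log canonical whenever the $H_i$ are the divisors of a basis of $W$ and the $D_j$ are those of a basis of $V$.
\end{defn}

Let $\cM_c$ be the normalized stack of $c$-semistable triples for which $(X,L)$ deforms to the Mukai model of genus $g$; see \S\ref{stack}.

\begin{thm}\label{mainthm2}
For every rational $0<c<1$ the stack $\cM_c$ has a projective good moduli space. The period map identifies it with $\cF(s)$, where
\[
s=s(c)=\frac{1-c}{c}.
\]
\end{thm}

The proof also gives a statement about Fano threefolds.

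\begin{cor}\label{maincor}
Let $g=3,4,6$ or $12$. Every polarized Du Val K3 surface $S$ of genus $g$ is an anticanonical divisor on a Gorenstein canonical Fano threefold $X$ that deforms to $\bP^3$, $Q$, $V_5$ or a smooth $V_{22}$ respectively, with $-K_X|_S$ a multiple of the polarization. The pair $(X,S)$ is unique up to isomorphism.
\end{cor}

\begin{rem}
We do not compute the walls or the coefficients of $\Delta$. We prove nothing for other boundary divisors with the same support. The condition in Definition \ref{defss} is a finite level analogue of K-semistability, and we do not claim that $\cM_c$ is a K-moduli stack.
\end{rem}

The proof has three steps. First, b-semiampleness gives a projective compactification of the space of embedded Mukai models, and on it we take an ordinary variation of GIT. Second, we show that semistable limits are admissible. Here it matters that \eqref{lc} uses $|L|$ itself and not its multiples: a divisor $E$ violating admissibility gives a destabilizing filtration of $V$. Third, a Hodge theoretic bound shows that the period map contracts no divisor of the stack of admissible triples. The GIT invariants are therefore exactly the automorphic forms with the prescribed poles.

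\subsection*{Relations to other works}
\subsubsection*{(1)}
The results of \cite{ADL23} and \cite{PSW} come from explicit K-moduli wall crossings, and they include the list of walls. For $g=3$, Corollary \ref{maincor} and an HKL theorem are already in \cite{ADL23}. The GIT quotients for $g\ge4$ were studied in \cite{LT21,GLT15}. The extension of the HKL program beyond degree $4$ was proposed by Greer, Laza, Li, Si and Tian; see the accounts in \cite{CWY,PSW}.

\subsubsection*{(2)}
Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ} show that a K-semistable degeneration of $V_{22}$ is determined by any Du Val anticanonical surface. They conjecture that, once all Gorenstein canonical degenerations are allowed, the stack of pairs is isomorphic to the stack of K3 surfaces of degree $22$. Corollary \ref{maincor} proves that this map is bijective on isomorphism classes. Proposition \ref{fibre} is a version, for canonical singularities and in higher dimension, of the dimension counts in \cite{Bea04,KLPZ}.

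\subsubsection*{(3)}
Basis type divisors are due to Fujita and Odaka \cite{FO18}. Our functional $\Phi_c$ is an algebraic variant of the quantized Ding functional of Berman and Witt Nystr\"om. Its relation to basis type divisors and balanced metrics on a fixed manifold is established in \cite{RTZ,Has}. Basis type divisors of a linear system also enter the K-moduli theory of \cite{Lin}. The function $w$ and the essential strata in Section \ref{sect3} are adapted from the Kontsevich--Soibelman weight function and the essential skeleton \cite{MN15,NX16}.

\subsection*{Organization of the paper}
Section \ref{sect2} fixes notation and recalls the results we quote. Section \ref{sect3} sets up the GIT problem and determines its semistable limits. Section \ref{sect4} studies the period map. Theorems \ref{mainthm1} and \ref{mainthm2} are proved in Section \ref{sect5}, and Corollary \ref{maincor} in Section \ref{sect6}.

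\section{Preliminaries on Mukai models and log Calabi--Yau pairs}\label{sect2}

\subsection{General members of linear systems}
We work over $\bC$. For dlt pairs, adjunction and inversion of adjunction we refer to \cite[Chapter 4]{Kol13}. Recall that the lc centres of a dlt pair are the components of the intersections of the divisors with coefficient one. They are normal, have rational singularities, and carry an effective different.

\begin{lem}\label{dlt}
Let $(Y,\Theta)$ be a pair with $\Theta$ reduced, and $\mathfrak d$ a linear system of $\bQ$-Cartier divisors. Let $U\subset Y$ be a dense open set on which $(Y,\Theta)$ is snc and $\mathfrak d$ is free. Assume that $A_{(Y,\Theta)}(E)>r\cdot\ord_E\mathfrak d$ for every $E$ with centre outside $U$. Let $H_j\in\mathfrak d$ be general.
\begin{enumerate}
\item If $0\le d_j\le1$ and $\sum d_j=r$, then $(Y,\Theta+\sum d_jH_j)$ is dlt and all its lc centres meet $U$.
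\item If $K_Y+\Theta+H_1+\dots+H_r\sim0$, then every minimal lc centre $T$ of $(Y,\Theta+H_1+\dots+H_r)$ is canonical and has $K_T\sim0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a log resolution of $(Y,\Theta)$ and $\mathfrak d$ that is an isomorphism over $U$. By Bertini's theorem the crepant boundary is snc. Its components over $Y\setminus U$ have coefficient less than one, which gives (1). In (2) the different on $T$ is effective with coefficients less than one. Its negative is the divisor of the residue of a rational top form, so it is integral, and hence zero.
\end{proof}

\subsection{Mukai models}
We use the following known facts.
\begin{itemize}
\item[(M1)] $L$ is very ample. A general member of $\cF$ comes from a unique pair $(X,W)$ up to isomorphism. This is classical for $g\le5$; see \cite{Muk88} for $6\le g\le10$ and \cite[Theorem 1.3]{BKM} for $g=12$. Counting parameters shows that a general pair has finite automorphism group.
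\item[(M2)] The members of $\cF$ that are not sections of a Mukai model lie on finitely many Noether--Lefschetz divisors \cite{LO19,LT21,GLT15}.
\item[(M3)] A smooth threefold cut out on $X$ by $r-1$ members of $|L|$ has $h^{2,1}=r-1$ \cite[\S12.2]{IP99}.
\end{itemize}

The next lemma, and its use in Lemma \ref{cone}, follow Wahl \cite{Wah97}.

\begin{lem}\label{wahl}
Let $Y$ be a projectively normal variety of codimension at least two, with ideal $I$ and coordinate ring $R$. Suppose that $I$ is generated by quadrics whose relations are generated by linear ones. Then $H^0(N_Y(j))=\Hom(I,R)_j=0$ for $j\le-2$.
\end{lem}

\begin{proof}
Only $j=-2$ needs an argument. A nonzero homomorphism of this degree sends a suitable basis $q_1,q_2,\dots$ of $I_2$ to $1,0,\dots,0$. Then $q_1$ occurs in no linear relation, and so in no relation. But it occurs in a Koszul relation.
\end{proof}

\begin{lem}\label{hodgenumbers}
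Let $Y$ be a smooth complete intersection of members of $|L|$ in a Mukai model, of dimension $m\ge4$. Then $h^{m-1,1}(Y)=0$.
\end{lem}

\begin{proof}
For $g=5$, $Y$ is $\bP^5$ or a quadric fourfold. For $7\le g\le10$ a general curve section of $X$ has Clifford index at least $3$, so Lemma \ref{wahl} applies to $X$ and its linear sections \cite{Sch91}. Now $H^1(\Omega_Y^{m-1})=H^1(T_Y(2-m))$. By the Euler and normal sequences this is a quotient of $H^0(N_Y(2-m))=0$.
\end{proof}

The following statement belongs to Fujita's theory of del Pezzo varieties. It is needed only for $g=7,8$.

\begin{lem}\label{cone}
Let $\overline Y$ be an arithmetically Cohen--Macaulay variety of dimension $r+1\ge5$. Suppose that some linear surface section $\Sigma$ is an anticanonically embedded Du Val del Pezzo surface of degree at least $8$. Then $\overline Y$ is a cone.
\end{lem}

\begin{proof}
Let $I$ and $R$ be the ideal and the coordinate ring of $\Sigma$. Lemma \ref{wahl} applies, because a hyperplane section is an elliptic normal curve of degree at least $5$. The surface is $\bP^2$, $\bP^1\times\bP^1$, $\mathbb F_1$ or the quadric cone, so $h^1(\Omega^1_\Sigma)\le2$. The quotient of $\Hom(I,R)_{-1}$ by the partial derivatives embeds in $\Ext^1(\Omega^1_\Sigma,\cO(-1))=H^1(\Omega^1_\Sigma)^\vee$. It therefore has dimension at most $2$.

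The coordinate ring of $\overline Y$ is a graded flat deformation of $R$ over $\bC[t_1,\dots,t_{r-1}]$. Its first order part consists of $r-1\ge3$ elements of $\Hom(I,R)_{-1}$. After a linear change of coordinates, the one attached to $t_1$ is zero. By Lemma \ref{wahl}, a graded embedded deformation is determined by its first order part. Hence $\overline Y$ is the cone over $\overline Y\cap\{t_1=0\}$.
\end{proof}

\subsection{The moduli part}
Let $\pi\colon\cX\to T$ be a flat projective family of normal varieties over a smooth variety. Let $D\ge0$ be a $\bQ$-divisor such that the generic fibre of $(\cX,D)$ is klt and $K_{\cX/T}+D\sim_\bQ\pi^*\cN$. The canonical bundle formula writes $\cN=B_T+\mathbf M_T$. The coefficient of a prime divisor in the discriminant $B_T$ is one minus the log canonical threshold of its preimage over its generic point, so $B_T\ge0$. Using crepant boundaries, one defines the moduli part $\mathbf M_{T'}$ on every birational model $T'$ of $T$.

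\begin{thm}\label{modulipart}
In this situation the following hold.
\begin{enumerate}
\item \cite[Theorem 1.5]{BFMT} There is a smooth projective model $T'$ such that $\mathbf M_{T'}$ is semiample and pulls back to the moduli part on all higher models.
\item \cite[\S8.4]{Kol07}, \cite{Amb05} Let $C$ be a smooth curve with a rational map to the open subset of $T$ over which $(\cX,D)$ is log smooth. Then the pullback of $\mathbf M_{T'}$ to $C$ is the moduli part of the induced family, as an extension of the pullback of $\cN$.
\item \cite[Theorem 3.3]{Amb05} If $T$ is a projective curve and $\deg\mathbf M_T\le0$, then $(\cX,D)$ becomes a product over an \'etale cover of a dense open subset of $T$.
\end{enumerate}
\end{thm}

Part (2) expresses the fact that, on a cover with unipotent monodromy, the moduli part is the canonical extension of a Hodge bundle, and canonical extensions commute with pullback.

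\subsection{The moduli stack}\label{stack}
A \emph{frame} of an admissible $(X,L)$ is a basis of $H^0(X,L)$. Admissibility says that $(X,\frac rk\sum_{j=1}^kH_j)$ is klt for $k>r$ general members $H_j\in|L|$. By vanishing and effective base point freeness, framed admissible pairs with the Hilbert polynomial of the Mukai model form a stack of finite type. It is Deligne--Mumford, since a polarized klt Calabi--Yau pair has finite automorphism group \cite[Proposition 4.6]{Amb05}.

Framed Mukai models form a smooth irreducible open subset $Z^\circ$ of the Hilbert scheme of $\bP^{N-1}$. Let $\cZ$ be the normalization of the closure of $Z^\circ$ in the above stack. It carries a universal family $\pi\colon(\cX,\cL)\to\cZ$ and the line bundle
\[
M=\pi_*(\omega_{\cX/\cZ}\otimes\cL^{r}).
\]
Put
\[
G=\SL_N,\qquad\bG=\Gr(r,N),\qquad\cP=\cZ\times\bG .
\]
By (M1), $\dim\cP=19+\dim G$. Let $\cP_c\subset\cP$ be the locus of $c$-semistable triples. We will see that it is open, and we set $\cM_c=[\cP_c/\PGL_N]$.

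\section{Semistable degenerations}\label{sect3}

\subsection{Lattices and a GIT problem}
Let $(C,0)$ be a smooth pointed curve with local ring $\cO$, function field $K$ and local parameter $t$. An \emph{arc} is a Mukai model $(X_K,L)$ over $K$ with an $r$-dimensional subspace $W_K\subset V_K=H^0(X_K,L)$. A basis of an $\cO$-lattice $\Lambda\subset V_K$ turns it into a $K$-point of $Z^\circ\times\bG$. We shrink $C$ and make finite base changes freely, so fractional powers of $t$ are allowed.

Fix a generator $\eta$ of $H^0(K_{X_K}+rL)$, and generators of $\det V_K$ and $\det W_K$. Define $d(\Lambda)$ and $d_W(\Lambda)$ by requiring that $t^{-d(\Lambda)}$ and $t^{-d_W(\Lambda)}$ times the last two generate $\det\Lambda$ and $\det(W_K\cap\Lambda)$. For a prime divisor $E$ over $0$ on a normal model of $X_K$, and $0\ne s\in V_K$, put
\[
\theta_E(s)=\frac{1+\ord_E(s^{-r}\eta\wedge dt/t)}{\ord_Et}.
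\]
Then $\theta_E(t^us)=\theta_E(s)-ru$ and $\theta_E(s+s')\le\max(\theta_E(s),\theta_E(s'))$. The value is unchanged if $E$ is replaced by a divisor above it after base change, keeping the same $t$. Define
\begin{align*}
w(\Lambda)&=\min_E\ \max_{s\in\Lambda}\ \theta_E(s),\\
\Phi_c(\Lambda)&=w(\Lambda)-c\,d_W(\Lambda)-(1-c)\tfrac rN\,d(\Lambda).
\end{align*}
Multiplying $\Lambda$ by a power of $t$ does not change $\Phi_c$.

We compute $w$ on two kinds of models. After a base change, and with $t$ the new parameter, there is a \emph{semistable model} $\cY\to C$ of $X_K$. It is smooth, projective over $C$, has reduced snc special fibre $\cY_0$, and $\Lambda$ generates a line bundle $\cH$ on it. Let $\Xi$ be the divisor of $\eta$ as a rational section of $K_{\cY/C}+r\cH$. It is supported on $\cY_0$, and
\begin{equation}\label{thetaY}
\max_{s\in\Lambda}\theta_E(s)=\frac{A_{(\cY,\cY_0)}(E)+\ord_E\Xi}{\ord_Et}.
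\end{equation}
So $w(\Lambda)$ is the smallest coefficient in $\Xi$ of a component of $\cY_0$.

An \emph{admissible filling} of $\Lambda$ is a family $(\cX,\cL)\to C$ of admissible pairs extending $(X_K,L)$ whose module of sections over $\cO$ is $\Lambda$. If $\eta$ generates $\omega_{\cX/C}\otimes\cL^r$, then
\begin{equation}\label{thetaX}
\theta_E(s)=\frac{A_{(\cX,X_0)}(E)-r\ord_Es}{\ord_Et}.
\end{equation}
By inversion of adjunction $w(\Lambda)=0$, and the minimum is attained only at $E=X_0$. Two admissible fillings of $\Lambda$ therefore agree in codimension one. They are isomorphic because $\cL$ is ample.

\begin{pro}\label{U}
There are an integer $a>0$ and a finite dimensional $G$-stable subspace $U\subset H^0(Z^\circ,M^a)$ such that, for every arc and every lattice,
\[
\min_{u\in U}\ \ord(u/\eta^a)=-a\,w(\Lambda).
\]
\end{pro}

\begin{proof}
Fix $k>r$ and let $P$ be the space of $k$-tuples of hyperplanes in $\bP^{N-1}$. On the universal family over $T=Z^\circ\times P$ put $D=\frac rk\sum H_j$. Then $\cN=M\boxtimes\cO(\frac rk,\dots,\frac rk)$. Take $T'$ as in Theorem \ref{modulipart}(1), choose $a$ sufficiently divisible with $a\mathbf M_{T'}$ free, and let $U'$ be its space of sections. This space does not depend on $T'$, so it is $G$-stable. Since $B_T\ge0$, it lies in
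\[
H^0(Z^\circ,M^a)\otimes H^0\big(P,\cO(\tfrac{ar}k,\dots,\tfrac{ar}k)\big).
\]
Let $U$ be the span of the components of its elements in the first factor.

Given an arc and a basis of $\Lambda$, add a general constant point of $P$ to obtain a $K$-point of $T$. Along it $U'$ has the same minimal order as $U$. By Theorem \ref{modulipart}(2), $U'$ generates $a$ times the moduli part of the family over $C$. On a semistable model, $\eta$ trivializes $K_{\cY/C}-\Xi+D$. The divisor $D$ is transverse to the strata of $\cY_0$ and has coefficients less than one. So the log canonical threshold of $\cY_0$ with respect to $(\cY,D-\Xi)$ is $1+w(\Lambda)$. Thus the discriminant has coefficient $-w(\Lambda)$, and the moduli part is generated by $t^{-w(\Lambda)}\eta$.
\end{proof}

Let $\widetilde Z$ be the normalization of the closure of $Z^\circ$ in the product of the Hilbert scheme with $\bP(U^\vee)$. Let $\widetilde Z\to\overline Z\to\bP(U^\vee)$ be the Stein factorization. Both are normal projective $G$-varieties. We again write $M$ for the pullback of $\frac1a\cO(1)$, which is ample on $\overline Z$.

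Apply Proposition \ref{U} to admissible fillings. It shows that the sections in $U$ have no poles and no common zero on the normal stack $\cZ$. We obtain an equivariant morphism, compatible with $M$,
\[
\varphi\colon\cP\longrightarrow\overline Z\times\bG .
\]
For rational $c\ge0$ let $(\overline Z\times\bG)^{ss}_c$ be the GIT semistable locus for $M\boxtimes\cO(c)$. A lattice $\Lambda$ has a limit point $y_\Lambda\in\overline Z\times\bG$, well defined up to $G$.

\begin{lem}\label{HM}
We have $y_\Lambda\in(\overline Z\times\bG)^{ss}_c$ if and only if $\Phi_c(\Lambda)\le\Phi_c(\Lambda')$ for all lattices $\Lambda'$, after every base change.
\end{lem}

\begin{proof}
Replace $a$ by a multiple so that $ac$ is an integer. Evaluate the sections of $M^a\boxtimes\cO(ac)$ at the $K$-point, using $\eta$ and the fixed generator of $\det W_K$. This gives a $K$-point $\hat y$ of a representation of $G$. By Proposition \ref{U},
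\[
\ord\hat y=-a\,\big(w(\Lambda)-c\,d_W(\Lambda)\big).
\]
Changing the frame by $h\in G(K)$ replaces $\hat y$ by $h\hat y$ and preserves $d$. Up to scaling and base change, every lattice arises in this way. So $\Lambda$ minimizes $\Phi_c$ exactly when $\ord h\hat y\le\ord\hat y$ for all $h$. This holds if some nonconstant homogeneous invariant is nonzero on the leading coefficient of $\hat y$. Otherwise a one-parameter subgroup $\rho$ sends that coefficient to zero, and $h=\rho(t^\epsilon)$ raises the order for small $\epsilon>0$.
\end{proof}

The main result of this section is the following.

\begin{thm}\label{key}
Let $c\in[0,1)\cap\bQ$. If $y_\Lambda\in(\overline Z\times\bG)^{ss}_c$, then $\Lambda$ has an admissible filling after a finite base change.
\end{thm}

\subsection{Essential strata}
Assume the hypothesis of Theorem \ref{key} and fix a semistable model $\cY$. Scale $\eta$ so that $w(\Lambda)=0$. Then $\Xi$ is effective and its support is not all of $\cY_0$. We call a stratum $Y$ of $\cY_0$ \emph{essential} if $Y\not\subset\Supp\Xi$. The iterated residue of $\eta\wedge dt/t$ along such a stratum is a nonzero rational section $\eta_Y$ of $K_Y+r\cH|_Y$.

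\begin{lem}\label{strata}
Let $Y$ be an essential stratum.
\begin{enumerate}
\item The restriction $\Lambda/t\Lambda\to H^0(Y,\cH)$ is injective.
\item Let $s_1,\dots,s_N$ be a basis of $\Lambda$ such that $s_1,\dots,s_r\in W_K$. Let $\Gamma$ be a prime divisor over $Y$, and put $b_i=1+\ord_\Gamma(s_i^{-r}\eta_Y)$. Then
\[
\frac cr\sum_{i=1}^rb_i+\frac{1-c}N\sum_{i=1}^Nb_i\ge0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $s\in\Lambda\setminus t\Lambda$ vanishes on $Y$. Let $E$ be the divisor obtained by blowing up $Y$. By \eqref{thetaY}, $\theta_E\le0$ on $\Lambda$, and $\theta_E(s)<0$. For small $\epsilon>0$ the lattice $\Lambda'=\Lambda+\cO t^{-\epsilon}s$ then has $w(\Lambda')\le0$. Also $d(\Lambda')>d(\Lambda)$ and $d_W(\Lambda')\ge d_W(\Lambda)$. As $c<1$, this contradicts Lemma \ref{HM}.

(2) Blow up $\cY$ away from the generic point of $Y$, so that $\Gamma$ is a divisor on the strict transform of $Y$, and the divisors of $t$ and of the forms $\omega_i=s_i^{-r}\eta\wedge dt/t$ are together snc. This is possible by (1). At the generic point of $\Gamma$ choose parameters $y_1,\dots,y_j,x$ adapted to this divisor, with $Y=\{y_1=\dots=y_j=0\}$. Each $\omega_i$ has a simple pole along every $\{y_l=0\}$ and order $b_i-1$ along $\{x=0\}$. So the divisor $E$ obtained by blowing up $\Gamma$ has $\theta_E(s_i)=\epsilon b_i$, where $\epsilon=1/\ord_Et$.

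The lattice $\Lambda'=\bigoplus\cO t^{\epsilon b_i/r}s_i$ therefore has $w(\Lambda')\le0$. Hence
\[
0\le\Phi_c(\Lambda')-\Phi_c(\Lambda)\le\epsilon\Big(\frac cr\sum_{i=1}^rb_i+\frac{1-c}N\sum_{i=1}^Nb_i\Big).\qedhere
\]
\end{proof}

Let $D=\frac rk\sum H_j$, where the $H_j$ are $k>r$ general members of $\Lambda$. Then $(\cY,D)$ is klt, $D$ is big over $C$, and $K_\cY+D\sim_{\bQ,C}\Xi$. By \cite{BCHM} an MMP over $C$ ends with a minimal model $\cY'$. Each step is $\Xi$-negative, so $\cY\setminus\Supp\Xi$ embeds in $\cY'$. The transform of $\Xi$ is nef over $C$ and supported on a proper part of the special fibre, so it is zero.

Thus $\eta$ trivializes $K_{\cY'/C}+r\cH'$, where $\cH'$ is the transform of $\cH$. By \eqref{thetaY}, Lemma \ref{dlt} applies to $(\cY',\cY'_0)$, the system $\Lambda$ and the open set $\cY\setminus\Supp\Xi$.

\begin{pro}\label{irreducible}
There is only one essential stratum, and $\cY_0'$ is irreducible.
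\end{pro}

\begin{proof}
The fibre $\cY'_0$ is connected. By Lemma \ref{dlt}, an intersection of two of its components would give an essential stratum of dimension less than $n$. So it suffices to exclude a minimal essential stratum $Y$ with $\dim Y\le n-1=r+1$. Suppose one exists. Every component of $\cY_0$ that meets $Y$ without containing it lies in $\Supp\Xi$. Hence $\eta_Y$ is a regular section.

\emph{Step 1.} Let $j\le r-1$, and suppose that the intersection $T=Y\cap H_1\cap\dots\cap H_j$ with general members of $\Lambda$ is nonempty and irreducible. The residue of $\eta_Y$ has a divisor $\Xi_T\in|K_T+(r-j)\cH|$. We claim that
\begin{equation}\label{kappa}
h^0(T,m\Xi_T)=1\quad\text{for all }m\ge0 .
\end{equation}
Add further general members $H_i$, $i>j$, with small coefficients $d_i$ of sum $r-j$. The transform $T'\subset\cY'$ is an lc centre of the resulting dlt pair. So it is normal, and with its effective different it is crepant birational to $(T,-\Xi_T+\sum_{i>j}d_iH_i|_T)$.

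Only finitely many prime divisors of $T'$ can have centre in $\Supp\Xi_T$, and the new members $H_i$ contain none of these centres. Such a divisor would thus have negative coefficient in the different, so there is none. A rational function with poles only on $\Xi_T$ is therefore regular on $T'$, and so constant.

\emph{Step 2.} Let $e$ be the dimension of the image of $Y$ in $\bP^{N-1}$. The image is nondegenerate by Lemma \ref{strata}(1), so $e\ge1$ and its degree is at least $N-e$. Suppose $e\le r$ and take $j=e-1$. Then $T$ is irreducible, and there is a fibration $f\colon T\to B$ over a smooth curve with $\cH|_T=f^*A$ and $\deg A\ge N-r\ge8$.

The bundle $f_*\omega_T$ is nonzero, because $\Xi_T\ge0$. Koll\'ar's vanishing theorem \cite{Kol86} gives $H^1(f_*\omega_T(b))=0$ for a point $b\in B$. By Riemann--Roch, $h^0(\Xi_T)\ge(r-j)\deg A-1>1$. This contradicts \eqref{kappa}. Hence $e=\dim Y=r+1$.

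\emph{Step 3.} Take $j=r-1$. Then $T$ is an irreducible surface and $\cH|_T$ is nef and big. Successively contract the $(-1)$-curves of $\cH$-degree zero. On the resulting surface the effective divisor $K+\cH$ is nef, hence semiample, hence zero by \eqref{kappa}. So this surface is a weak del Pezzo surface of some degree $d\le9$, with $\cH=-K$.

By Kawamata--Viehweg vanishing, $H^1(\cO)$ of $Y$ and of each intermediate section embeds in $H^1(\cO_T)=0$. So $H^0(Y,\cH)\to H^0(T,\cH)$ is onto and $h^0(Y,\cH)=d+r$. Thus $9\ge d\ge N-r$. By Table \ref{tab} this is impossible unless $g=7$ or $8$, and then $d\ge8$ and $r\ge6$.

\emph{Step 4.} In these two cases let $\overline Y$ be the image of $Y$ under the complete system $|\cH|$. By Bertini's theorem its successive sections by $H_1,\dots,H_{r-1}$ are integral. The last of them is the anticanonical model of the del Pezzo surface. So $Y\to\overline Y$ is birational, and $\overline Y$ is normal and arithmetically Gorenstein with $\omega_{\overline Y}=\cO(-r)$. The section $\eta_Y$ generates $\omega_{\overline Y}(r)$.

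By Lemma \ref{cone}, $\overline Y$ is a cone with vertex some point $x$, over a variety with dualizing sheaf $\cO(1-r)$. The exceptional divisor $\Gamma$ of the blowup of $x$ has log discrepancy $r-1$. Choose the basis in Lemma \ref{strata}(2) so that at most one $s_i$ is nonzero at $x$. That one has $b_i=r-1$, and the others have $b_i=-1$. So $\sum_{i\le r}b_i\le0$ and $\sum_{i\le N}b_i\le r-N<0$. This contradicts Lemma \ref{strata}(2).
\end{proof}

\subsection{Proof of Theorem \ref{key}}
Let $D'$ be the transform of $D$, and let $\cX$ be the log canonical model of $(\cY',(1+\epsilon)D')$ over $C$, for small $\epsilon>0$ \cite{BCHM}. Its generic fibre is $X_K$, and its special fibre $X_0$ is the transform of $\cY_0'$. The transform $\cL$ of $\cH$ is an ample $\bQ$-Cartier Weil divisor, and $\eta$ trivializes $K_{\cX/C}+r\cL$. By \eqref{thetaY} and Proposition \ref{irreducible}, we have $A_{(\cX,X_0)}(E)>r\ord_E\Lambda$ for every $E\neq X_0$. So Lemma \ref{dlt} applies to $(\cX,X_0)$.

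Take general members $H_1,\dots,H_r$ of $\Lambda$. Then $\cS=\bigcap H_i$ is a normal threefold whose general fibre is a smooth K3 surface. Its special fibre $S$ is reduced and connected, and is a union of minimal lc centres. Hence $S$ is irreducible and Du Val. It follows that $\cS$ has only isolated hypersurface singularities. The base locus $\mathrm{Bs}$ of $\Lambda$ is a proper closed subset of $S$, so it has codimension at least two in $\cS$.

We claim that $\cL$ is Cartier. This is clear outside $\mathrm{Bs}$. Let $\nu\colon\widetilde\cX\to\cX$ be the index one cover of $\cL$ near a point $x\in\mathrm{Bs}$. It is klt, hence Cohen--Macaulay, and has a single point over $x$. The divisors $\nu^*H_i$ are Cartier, so their intersection $\widetilde\cS$ is Cohen--Macaulay. It is \'etale over $\cS\setminus\mathrm{Bs}$, so it is normal. By purity it is a connected \'etale cover of a punctured neighbourhood of $x$ in $\cS$. The link of an isolated threefold hypersurface singularity is simply connected. Therefore $\deg\nu=1$, which proves the claim.

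By adjunction $(X_0,\cL|_{X_0})$ is admissible, and by vanishing it has $h^0=N$. Lemma \ref{strata}(1) then shows that $\Lambda$ is the full module of sections of $\cL$. \qed

\subsection{The good moduli space}
\begin{thm}\label{gms}
Let $c\in[0,1)\cap\bQ$. Then $\cP_c=\varphi^{-1}\big((\overline Z\times\bG)^{ss}_c\big)$, and $\varphi$ makes $(\overline Z\times\bG)^{ss}_c$ the coarse moduli space of $\cP_c$. Consequently $\cM_c$ has the projective good moduli space $(\overline Z\times\bG)\q_cG$.
\end{thm}

\begin{proof}
Any point $(X_0,L_0,W_0)$ of $\cP$ is the special fibre of an admissible filling of some lattice $\Lambda$. Normalize $\eta$ as in \eqref{thetaX}.

Suppose that $y_\Lambda$ is semistable. The essential stratum is birational to $X_0$, and in Lemma \ref{strata}(2) we have $b_i=A_{X_0}(\Gamma)-r\ord_\Gamma s_i$. There is a basis of $H^0(L_0)$ compatible both with $W_0$ and with the filtration by $\ord_\Gamma$. It maximizes both sums of vanishing orders in \eqref{lc}. So the triple is $c$-semistable.

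Conversely, suppose that the triple is $c$-semistable, and let $\Lambda'$ be another lattice. Choose bases $s_i$ of $\Lambda$ and $e_j$ of $W_K\cap\Lambda$ such that $t^{-u_i}s_i$ and $t^{-v_j}e_j$ are bases of $\Lambda'$ and $W_K\cap\Lambda'$. Let $E$ compute $w(\Lambda')$. Inversion of adjunction and \eqref{thetaX} give
\begin{align*}
0&\le\frac cr\sum_j\theta_E(e_j)+\frac{1-c}N\sum_i\theta_E(s_i)\\
&\le w(\Lambda')-c\sum_jv_j-(1-c)\frac rN\sum_iu_i=\Phi_c(\Lambda')-\Phi_c(\Lambda).
\end{align*}
So $y_\Lambda$ is semistable by Lemma \ref{HM}.

The valuative criteria may be tested on arcs whose generic point lies in the dense open set $Z^\circ\times\bG$. Theorem \ref{key} and the uniqueness of fillings thus show that $\cP_c\to(\overline Z\times\bG)^{ss}_c$ is proper.

Suppose that a fibre has positive dimension. Then there is a nonconstant map from a smooth projective curve $B$ to $\cZ$ with $\deg M=0$. Take $k>N$ general constant hyperplanes and $D=\frac rk\sum H_j$ on the family over $B$. The discriminant is effective, so $\deg\mathbf M_B\le0$. By Theorem \ref{modulipart}(3) the family, with the divisors $H_j$, is generically isotrivial. These divisors determine $L$ and the frame up to a scalar. So the map is constant, a contradiction.

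Finally, $\overline Z$ is normal and its function field is algebraically closed in that of $Z^\circ$. Zariski's main theorem finishes the proof.
\end{proof}

\section{The period map}\label{sect4}

\subsection{Semistability of Mukai models}
\begin{lem}\label{sigma}
After replacing $a$ by a multiple, there is a nonzero $\sigma\in H^0(\overline Z,M^a)^G$. For $g\le10$ it is unique up to a scalar, and its zero locus on $\cZ$ is exactly $\cZ\setminus Z^\circ$.
\end{lem}

\begin{proof}
Let $X$ be the Mukai model; for $g=12$ take the Mukai--Umemura threefold. Let $\hat z$ be a point over $X$ in the affine cone over $\overline Z$. A semisimple group $H$ with a dense orbit in $X$ acts on $V$ and fixes $\hat z$. We claim that $G\hat z$ is closed. If not, there is a nontrivial one-parameter subgroup $\rho$ of $G$ commuting with $H$ such that $\lim_{t\to0}\rho(t)\hat z$ exists \cite[Corollary 4.5]{Kem78}. For $g\ne6,12$ this is impossible, as $V$ is irreducible.

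For $g=6,12$ we have $r=1$ and $H=\SL_2$. The irreducible summands $V^i$ of $V$ have dimensions $13,9,1$ and $13,1$ respectively. The only closed orbit in $X$ is a rational curve of $L$-degree $12$ \cite{MU83}. The first summand restricts isomorphically to the sections of $L$ on this curve, so it has no base points on $X$. Let $D_i\in|V^i|$ be general. The global log canonical threshold of $V_5$ is $\frac12>\frac{10}{23}$ \cite{CS08}. The invariant anticanonical divisor of the Mukai--Umemura threefold has threshold $\frac56>\frac1{14}$ \cite{Don08}. Hence $(X,\sum p_iD_i)$ is lc for all $p_i$ close to $\dim V^i/N$ with $\sum p_i=1$.

Take the constant arc, with $\Lambda=V\otimes\cO$ and $w(\Lambda)=0$. The subgroup $\rho$ gives a lattice $\Lambda'=\bigoplus t^{-u_i}V^i\otimes\cO$ with $u\ne0$ and $\sum u_i\dim V^i=0$. The existence of the limit means $w(\Lambda')\le0$. But \eqref{thetaX} gives $w(\Lambda')\ge\sum p_iu_i$, as in the proof of Theorem \ref{gms}, and this is positive for a suitable $p$. The claim follows, and with it the existence of $\sigma$.

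For $g\le10$, $Z^\circ$ is one orbit. Its image is dense and closed in $\overline Z^{ss}$, so it equals $\overline Z^{ss}=\{\sigma\neq0\}$. By Theorem \ref{gms} with $c=0$, its preimage in $\cZ$ is $Z^\circ$.
\end{proof}

\begin{lem}\label{generic}
A general point of $\cP$ lies in $\cP_c$ for all $c\in[0,1)$.
\end{lem}

\begin{proof}
For $c=0$ this follows from Lemma \ref{sigma} and Theorem \ref{gms}. Log canonicity is a convex condition. So it suffices to show that $(X,\sum H_i)$ is lc for every basis of $W$, provided $W$ cuts out a smooth surface $S$.

The pair is snc near $S$. Put $B=(1-\epsilon)\sum H_i+\epsilon\sum H_i'$, where $H'_i$ is a general basis of $W$. Then $K_X+B\sim_\bQ0$, and $S$ is a connected component of the non-klt locus. If $(X,\sum H_i)$ is not lc, then for small $\epsilon$ the pair $(X,B)$ is not lc at some point outside $S$. But a projective pair with $-(K_X+B)$ nef and disconnected non-klt locus is lc \cite[Theorem 1.1]{FS23}.
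\end{proof}

\subsection{The Du Val locus}
Let $\cP^{\dv}\subset\cP$ be the open set where $W$ cuts out a Du Val surface $S$. By adjunction and vanishing, $S$ is a K3 surface. We get the period map
\[
p\colon\cP^{\dv}\longrightarrow\cF,\qquad p^*\lambda=M\boxtimes\cO(1),
\]
where the equality is the adjunction formula.

\begin{lem}\label{big}
The complement of $\cP^{\dv}$ in $\cP$ has codimension at least two.
\end{lem}

\begin{proof}
By Lemma \ref{dlt}, the complement contains no fibre of $\cP\to\cZ$. Over a point of $Z^\circ$, a general line in $\bG$ is a Lefschetz pencil on a smooth threefold, so it avoids the complement. Every divisor of $\bG$ meets every line, so in these fibres the complement has codimension at least two.
\end{proof}

\begin{pro}\label{surj}
The map $p$ is surjective.
\end{pro}

\begin{proof}
Let $S'$ be a member of $\cF$, and $\cS'\to C$ a general polarized deformation of it. After a base change its generic fibre comes from an arc, which is $c$-semistable for all $c\in[0,1)$ by Lemma \ref{generic}. The locus $(\overline Z\times\bG)^{ss}_c$ is constant for $c$ in some interval $[c_0,1)$ \cite{DH98}. By semistable reduction in GIT \cite[Lemma 5.3]{Mum77}, some lattice $\Lambda$ has its limit in this locus. Let $\cX$ be its admissible filling, and $H_i$ the divisors of a basis of $W_K\cap\Lambda$.

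Letting $c\to1$ in \eqref{lc} shows that $(X_0,\sum H_i|_{X_0})$ is lc. By adjunction and its inversion, $\cS=\bigcap H_i$ is a family with trivial canonical bundle such that $(\cS,S_0)$ is lc. The pairs $(\cS,S_0)$ and $(\cS',S')$ are both lc and Calabi--Yau over $C$, with the same generic fibre, so they are crepant birational. The second is plt, and so it has only one lc place. Hence the first is plt too, and $S_0$ is Du Val. Its period is that of $S'$.
\end{proof}

\subsection{The dimension of the fibres}
\begin{lem}\label{hodge}
Let $Y$ be a projective variety of dimension $m\ge3$ with rational singularities and $H^i(\cO_Y)=0$ for $i>0$. If $Y_t$ is a projective smoothing of $Y$, then $\dim\gr_F^{m-1}H^m(Y)\le h^{m-1,1}(Y_t)$.
\end{lem}

\begin{proof}
The weights of $H^m(Y)$ are at most $m$. So in the Deligne splitting $\gr_F^{m-1}=I^{m-1,0}\oplus I^{m-1,1}$. The space $\gr^0_FH^m(Y)$ is a quotient of $H^m(\cO_Y)=0$, so $I^{m-1,0}=0$ by Hodge symmetry.

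Let $0\ne\alpha\in I^{m-1,1}$. Its pullback to a resolution $\widetilde Y$ is nonzero, since the kernel of the pullback is $W_{m-1}$. It is primitive, since $H^{m-2,0}(\widetilde Y)=0$. By the Hodge--Riemann relations $\int_Y\alpha\cup\bar\alpha\ne0$. Specialization to the limit cohomology preserves this integral and is a morphism of mixed Hodge structures. So $I^{m-1,1}$ embeds in $\gr_F^{m-1}H^m_{\lim}$, which has dimension $h^{m-1,1}(Y_t)$.
\end{proof}

\begin{pro}\label{fibre}
Every fibre of $p$ has dimension at most $\dim G$.
\end{pro}

\begin{proof}
Let $B_0$ be a smooth \'etale chart of a dense open part of a reduced component of a fibre. Let $B\to B_0$ parametrize general $r$-tuples $H_1,\dots,H_r\in|W|$. It has relative dimension $r(r-1)$. So we must show that $\dim B\le\dim G+r(r-1)$.

\emph{Step 1.} Take a general $b\in B$. Put $D=\sum H_i$ and $X_I=\bigcap_{i\in I}H_i$, with $X_\emptyset=X$. Let $\Sigma$ be the non-snc locus of $(X,D)$. By Bertini's theorem $\Sigma\subset\Sing X\cup\Sing S$, and the pair is dlt outside $S$.

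Choose a Cartier divisor $J$ containing $\Sigma$ but not $S$. Since $S$ is klt, repeated inversion of adjunction shows that $(X,D+\epsilon J)$ is lc near $S$. So no lc centre lies in $\Sigma$, and $(X,D)$ is dlt. Each $X_I$ is connected, so it is a normal variety with rational singularities. A smooth point of $X_I$ is a smooth point of $X$. Therefore
\begin{equation}\label{codim}
\dim(\Sigma\cap X_I)\le\dim X_I-2 .
\end{equation}

\emph{Step 2.} After shrinking $B$, choose a simultaneous log resolution $\widetilde X\to X$ that is an isomorphism outside $\Sigma$. Let $E$ be the reduced divisor over $\Sigma$, and mark strict transforms with a tilde. Let $\Omega$ generate $\omega_X(D)$. As $(X,D)$ is dlt and $K_X+D$ is Cartier, $\Omega$ has no pole along $E$. Contracting the Kodaira--Spencer class of $(\widetilde X,\widetilde D+E)$ with $\Omega$ gives a linear map
\[
\kappa\colon T_bB\longrightarrow H^1(\widetilde X,\mathcal E),\qquad\mathcal E=\Omega^{n-1}_{\widetilde X}\big(\log(\widetilde D+E)\big)(-E).
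\]

Contraction with $\Omega$ is an isomorphism of sheaves on $X\setminus\Sigma$. So a vector in $\ker\kappa$ induces the trivial first order deformation of $(X\setminus\Sigma,D)$. Since $X$ is normal and $\Sigma$ has codimension at least two, the deformation of $X$, of the $H_i$ and of $L=\cO(H_1)$ is trivial. Only the frame can move. The map from $B$ to the stack of framed tuples $(X,L,H_1,\dots,H_r)$ is quasi-finite, hence unramified at the general point $b$. Thus $\dim\ker\kappa\le\dim G$.

\emph{Step 3.} Filter $\mathcal E$ by the number of poles along $\widetilde D$. The graded pieces are sums of the sheaves $\Omega^{m-1}_{\widetilde X_I}(\log E)(-E)$, one for each $I$, where $m=\dim X_I$. By \eqref{codim},
\[
H^1\big(\Omega^{m-1}_{\widetilde X_I}(\log E)(-E)\big)=\gr_F^{m-1}H^m_c(X_I\setminus\Sigma)=\gr_F^{m-1}H^m(X_I).
\]
The last quotient has $X_I=S$ and contributes $\gr^1_FH^2(S)\subset H^{1,1}(\widetilde S)$. The composite of $\kappa$ with the map to this space is the derivative of the period of $S$, which is zero on $B$.

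Each other $X_I$ is a Fano variety with rational singularities, and it deforms to a smooth section of a Mukai model. By Lemmas \ref{hodge} and \ref{hodgenumbers}, those with $m\ge4$ contribute nothing. By Lemma \ref{hodge} and (M3), each of the $r$ threefolds contributes at most $r-1$. So $\kappa$ has rank at most $r(r-1)$.
\end{proof}

\section{Moduli of Fano pairs v.s.\ HKL}\label{sect5}

Let $E$ be a prime divisor of $\cP$. It meets $\cP^{\dv}$ by Lemma \ref{big}. It has dimension $18+\dim G$, so by Proposition \ref{fibre} it dominates either $\cF$ or a prime divisor $H$ of $\cF$. In the second case we write $E\to H$. Since $\cF$ is $\bQ$-factorial and $p$ is surjective, every $H$ occurs. With $\sigma$ as in Lemma \ref{sigma}, define
\begin{equation}\label{Delta}
\Delta=\sum_H\delta_HH,\qquad\delta_H=\min_{E\to H}\ \frac{\ord_E\sigma}{a\cdot\ord_E(p^*H)}.
\end{equation}
This is a finite sum with nonnegative coefficients.

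\begin{thm}\label{rings}
Put $\mathcal A_{k,m}=M^{k+m}\boxtimes\cO(k)$. For all sufficiently divisible $k,m\ge0$ there are isomorphisms, compatible with products,
\[
H^0(\overline Z\times\bG,\mathcal A_{k,m})^G\cong H^0(\cP,\mathcal A_{k,m})^G\cong H^0(\cF,k\lambda+m\Delta).
\]
\end{thm}

\begin{proof}
By (M1), an invariant rational section of $\mathcal A_{k,m}$ on $\cP$ has the form $p^*f\cdot\sigma^{m/a}$, for a unique rational section $f$ of $\lambda^k$. Such a section is regular along every divisor that dominates $\cF$. It is regular along all $E\to H$ if and only if $\ord_Hf\ge-m\delta_H$. As $\cP$ is normal, this gives the second isomorphism.

The first map is $\varphi^*$, which is injective. We may replace $\overline Z$ by $\widetilde Z$ without changing the sections. Let $h\in H^0(\cP,\mathcal A_{k,m})^G$, viewed as a rational section on $\widetilde Z\times\bG$.

Assume first that $m>0$, and put $c=k/(k+m)<1$. Take an arc through a general point of a prime divisor of the semistable locus for $c$. By Theorem \ref{key} it extends to $\cP$ after a base change. The two extensions of $M^a$ along the arc agree, because $U$ generates both. So $h$ has no pole on the semistable locus, which is nonempty by Lemma \ref{generic}. A power of $h$ then descends to a section of an ample line bundle on the GIT quotient, and a further power comes from a global invariant section. By normality $h$ is regular on $\widetilde Z\times\bG$.

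If $m=0$, this argument shows that $h^j\sigma$ is regular for every $j$. So $h$ is regular in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
For $s=m/k>0$ we have $c=k/(k+m)=1/(1+s)$. Theorem \ref{rings} gives $\cF(s)\cong(\overline Z\times\bG)\q_cG$, compatibly with $p$. Now apply Theorem \ref{gms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
(1) The bundles $M$ and $M\boxtimes\cO(1)$ are semiample on the projective variety $\overline Z\times\bG$. So their bigraded section ring is finitely generated, and so is its ring of $G$-invariants. By Theorem \ref{rings}, a Veronese subring of finite index in the ring in (1) is finitely generated. Hence so is the whole ring.

(2) The Koecher principle gives $\cF(0)=\cF^*$. Variation of GIT \cite{DH98} gives the finiteness and rationality of the walls. The divisor $\lambda+s\Delta$ is big with finitely generated section ring, and $\cF^*\setminus\cF$ has codimension at least two. So $\cF^*\dashrightarrow\cF(s)$ is a birational contraction, and it contracts the divisors in the stable base locus \cite[Lemma 1.6]{HK00}. It is an isomorphism on $\cF\setminus\Supp\Delta$, since $\lambda$ is ample.

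Let $s<s'$, and let $H$ be a prime divisor of $\cF$ that survives in $\cF(s')$. Then $H$ is not in the stable base locus of $\lambda+s'\Delta$. Now $\lambda+s\Delta$ is the sum of a nonnegative multiple of this divisor and a positive multiple of $\lambda$. So $H$ survives in $\cF(s)$, and $\cF(s)\dashrightarrow\cF(s')$ is a birational contraction.

(3) By Lemma \ref{sigma}, $\delta_H=0$ exactly when some $E\to H$ meets $Z^\circ\times\bG$. This means that the general member of $H$ is a section of $X$. With (M2), this describes $\Supp\Delta$.

On the orbit $Z^\circ$ the section $\sigma$ trivializes $M^a$. So restriction to $Z^\circ\times\bG$ embeds $R(\cF,\lambda+s\Delta)$, in sufficiently divisible degrees, into the finitely generated ring
\[
A=\bigoplus_kH^0(\Gr(r,V),\cO(k))^{\Aut(X)},
\]
where $k$ runs over the multiples of a fixed sufficiently divisible integer. Since $\sigma$ vanishes on all of $\cZ\setminus Z^\circ$, each generator of $A$ extends to $\cP$ after multiplication by a power of $\sigma$. For $s\gg0$ the embedding is therefore onto in sufficiently divisible degrees, and $\cF(s)=\Proj A=\overline M^{GIT}$.
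\end{proof}

\section{Further discussion}\label{sect6}

\subsection{Application to Fano threefold pairs}
\begin{proof}[Proof of Corollary \ref{maincor}]
Here $r=1$. A general anticanonical divisor on a Gorenstein canonical Fano threefold is Du Val \cite{Rei83}. So $(X,-K_X)$ is admissible, and the pairs in the statement are those parametrized by $\cP^{\dv}$. Existence is Proposition \ref{surj}.

We claim that $[\cP^{\dv}/\PGL_N]$ is separated. Let $(\cX,\cS)$ and $(\cX',\cS')$ be two families over $(C,0)$ with the same smooth generic fibre. The pairs $(\cX,X_0+\cS)$ and $(\cX',X_0'+\cS')$ are dlt and crepant birational. So $X_0'$ is either $X_0$ or the divisor of a weighted blowup of $X_0\cap\cS$. In the second case the pair induced on it by adjunction has two lc places, whereas $(X_0',S_0')$ is plt with one. Thus $\cX$ and $\cX'$ agree in codimension one. They are isomorphic because $-K$ is ample, and the claim follows.

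In particular the stabilizers are finite. By Proposition \ref{fibre} and (M1), the coarse space of this stack is quasi-finite and birational over the normal variety $\cF$. By Zariski's main theorem and surjectivity it is $\cF$. This gives uniqueness.
\end{proof}

\subsection{Explicit walls and K-moduli}
For a given divisor over $X$, condition \eqref{lc} is a finite computation. For example, take $g=4$ and let $X$ be a quadric of rank four. The blowup of the vertex has log discrepancy $2$. A compatible basis of $H^0(X,\cO(3))$ has $1,4,9,16$ elements of orders $0,1,2,3$. So semistability requires $2\ge\frac{70}{30}(1-c)$, and this quadric does not occur in $\cF(s)$ for $s>6$.

\begin{question}
What are the coefficients $\delta_H$ and the walls for $g\ge4$?
\end{question}

Our proof of admissibility does not apply to K-stability, where $|L|$ is replaced by $|mL|$ with $m\to\infty$. For $\bP^3$ the following question has a positive answer by \cite{ADL23}.

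\begin{question}
Let $(X,cS)$ be a K-semistable degeneration of $Q$, $V_5$ or $V_{22}$ with an anticanonical divisor, where $0<c<1$. Is $X$ Gorenstein?
\end{question}

\begin{thebibliography}{BCHM10}

\bibitem[ADL23]{ADL23} K. Ascher, K. DeVleming, Y. Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. 232 (2023).

\bibitem[Amb05]{Amb05} F. Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem[BFMT25]{BFMT} B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[BKM25]{BKM} A. Bayer, A. Kuznetsov, E. Macr\`i, \emph{Mukai models of Fano varieties}, preprint (2025).

\bibitem[Bea04]{Bea04} A. Beauville, \emph{Fano threefolds and K3 surfaces}, The Fano Conference, Torino, 2004.

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

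\bibitem[CS08]{CS08} I. Cheltsov, C. Shramov, \emph{Log canonical thresholds of smooth Fano threefolds}, Russian Math. Surveys 63 (2008).

\bibitem[CWY22]{CWY} Y. Chen, H. Wu, H. Yao, \emph{Compactifications of moduli space of (quasi-)trielliptic K3 surfaces}, arXiv:2212.14635.

\bibitem[DH98]{DH98} I. Dolgachev, Y. Hu, \emph{Variation of geometric invariant theory quotients}, Publ. Math. IH\'ES 87 (1998).

\bibitem[Don08]{Don08} S. Donaldson, \emph{K\"ahler geometry on toric manifolds, and some other manifolds with large symmetry}, Handbook of geometric analysis 1, 2008.

\bibitem[FS23]{FS23} S. Filipazzi, R. Svaldi, \emph{On the connectedness principle and dual complexes for generalized pairs}, Forum Math. Sigma 11 (2023).

\bibitem[FO18]{FO18} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[GLT15]{GLT15} F. Greer, Z. Li, Z. Tian, \emph{Picard groups on moduli of K3 surfaces with Mukai models}, Int. Math. Res. Not. (2015).

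\bibitem[Has21]{Has} Y. Hashimoto, \emph{Anticanonically balanced metrics and the Hilbert--Mumford criterion for the $\delta_m$-invariant of Fujita--Odaka}, arXiv:2104.12346.

\bibitem[HK00]{HK00} Y. Hu, S. Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem[IP99]{IP99} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[KLPZ26]{KLPZ} A.-S. Kaloghiros, Y. Liu, A. Petracci, J. Zhao, \emph{The boundary of K-moduli of prime Fano threefolds of genus twelve}, arXiv:2603.29827.

\bibitem[Kem78]{Kem78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[KMLS26]{Lin} \emph{K-moduli for linear systems on Fano varieties}, arXiv:2612.22329.

\bibitem[Kol86]{Kol86} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).

\bibitem[Kol07]{Kol07} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, Flips for 3-folds and 4-folds, Oxford, 2007.

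\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge, 2013.

\bibitem[LO19]{LO19} R. Laza, K. O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, Compos. Math. 155 (2019).

\bibitem[LT21]{LT21} Z. Li, Z. Tian, \emph{Moduli space of quasi-polarized K3 surfaces of degree 6 and 8}, Chin. Ann. Math. Ser. B 42 (2021).

\bibitem[Loo03]{Loo03} E. Looijenga, \emph{Compactifications defined by arrangements II}, Duke Math. J. 119 (2003).

\bibitem[Muk88]{Muk88} S. Mukai, \emph{Curves, K3 surfaces and Fano 3-folds of genus $\le10$}, Algebraic geometry and commutative algebra I, Kinokuniya, 1988.

\bibitem[MU83]{MU83} S. Mukai, H. Umemura, \emph{Minimal rational threefolds}, Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[Mum77]{Mum77} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem[MN15]{MN15} M. Musta\c t\u a, J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

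\bibitem[NX16]{NX16} J. Nicaise, C. Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).

\bibitem[PSW23]{PSW} L. Pan, F. Si, H. Wu, \emph{K-moduli of log Del Pezzo pairs}, arXiv preprint (March 2023).

\bibitem[Rei83]{Rei83} M. Reid, \emph{Projective morphisms according to Kawamata}, Warwick preprint (1983).

\bibitem[RTZ20]{RTZ} Y. Rubinstein, G. Tian, K. Zhang, \emph{Basis divisors and balanced metrics}, arXiv:2008.08829.

\bibitem[Sch91]{Sch91} F.-O. Schreyer, \emph{A standard basis approach to syzygies of canonical curves}, J. Reine Angew. Math. 421 (1991).

\bibitem[Wah97]{Wah97} J. Wahl, \emph{On cohomology of the square of an ideal sheaf}, J. Algebraic Geom. 6 (1997).

\end{thebibliography}
\end{document}
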